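\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\chf}{\mathbf{1}}

\begin{document}
\title[Brenier maps and Schr\"odinger bridges]{Brenier maps and Schr\"odinger bridges:\\ dimension-free $L^p$ estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be a log-concave probability measure on $\R^d$ and $\nu$ any probability measure with a finite moment of order $p\in(1,\infty)$. A quadratic criterion singles out two ways of moving $\mu$ to $\nu$: a) the {\em Brenier map} $T$, and b) the {\em Schr\"odinger bridge} with noise level $\eps>0$. We prove that both remain optimal, up to a factor depending on $p$ alone, when the displacement is measured in $L^p$. Namely, $\|T-\id\|_{L^p(\mu)}\le C_pW_p(\mu,\nu)$, and the endpoints of the bridge obey the same bound once the unavoidable term $\sqrt{d\eps}$ is added to the Wasserstein distance. This is a nonlinear Calder\'on--Zygmund inequality which is uniform in the dimension, in the two measures and in the noise level. In particular, the bound for the Brenier map persists on the Wiener space.
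\end{abstract}
\maketitle

\section{Introduction}
This paper asks how a transport chosen for the quadratic cost performs when it is judged by another power of the distance. The real line provides the model case. If $\mu$ has no atoms, the increasing map $T$ which sends $\mu$ to $\nu$ is optimal for all convex costs at once, so that
\begin{equation}\label{e:line}
\|T-\id\|_{L^p(\mu)}=W_p(\mu,\nu),\qquad p\ge1,
\end{equation}
where $W_p$ is the Wasserstein distance of order $p$. In $\R^d$ the increasing map is replaced by the Brenier map, that is, the gradient of a convex function which sends $\mu$ to $\nu$ (see \cite{Br} and \cite{McC}). It satisfies (\ref{e:line}) for $p=2$, but in general for no other $p$.

We shall prove that, whenever $\mu$ is log-concave,
\begin{equation}\label{e:intro}
\|T-\id\|_{L^p(\mu)}\le C_p\,W_p(\mu,\nu),\qquad 1<p<\infty,
\end{equation}
with a constant that depends on nothing but $p$. The target $\nu$ may be singular and need not be close to $\mu$. The same argument covers the Schr\"odinger bridge, which is Brownian motion conditioned to have the laws $\mu$ and $\nu$ at times $0$ and $1$, uniformly in the variance of the noise.

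Brenier \cite{Br} showed that his map is a nonlinear counterpart of the Helmholtz projection of a vector field onto gradients. Accordingly, the linearisation of (\ref{e:intro}) at $\nu=\mu$ says that this projection is bounded on $L^p(\mu)$. For log-concave measures the linear statement, with a dimension-free constant, follows from Bakry's theorem on Riesz transforms \cite{Ba}. Thus (\ref{e:intro}) is the nonlinear form of that theorem.

Several earlier works control optimal displacements in norms stronger than the one being minimised. Bouchitt\'e, Jimenez and Rajesh \cite{BJR} bound $\|T-\id\|_\infty$ by a multiple of $W_2^{2/(d+2)}$ when the density of $\mu$ is bounded from below on a bounded convex domain. The harmonic approximation of Goldman and Otto \cite{GO}, developed further in \cite{GHO}, compares $T-\id$ on large balls with the gradient of a solution of a Poisson equation. The work closest to ours is that of Goldman, Koch and Trevisan \cite{GKT}. They use large-scale regularity to obtain a Calder\'on--Zygmund type estimate for the matching of two uniform random samples on the torus in dimension $d\geq 3$: every moment of the displacement has the expected order, up to logarithmic factors. They allow general power costs and two atomic measures, which we do not treat. All these estimates depend on the dimension. So does the stability of Brenier maps from a log-concave source to two arbitrary bounded targets, which is moreover only H\"older \cite{WW}. We are not aware of an earlier bound of the form (\ref{e:intro}) that is uniform in $d$.

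Two obstacles stand in the way of such a bound. As $T$ is not linear in the data, interpolation and duality cannot be applied to it. The usual substitute is to work on balls, where the monotonicity of $T$ spreads one large displacement over a set of comparable diameter. This step, like the covering arguments that accompany it, loses a factor exponential in $d$.

Our proof uses no balls. We glue the quadratic plan to a $W_p$-optimal plan along $\nu$, which produces two random variables $X$ and $X'$ with the {\em same} law $\mu$. Convexity supplies a function $h$ that increases by about $|X'-X|^2$ from $X$ to $X'$, up to errors controlled by $W_p$. Since $h(X)$ and $h(X')$ have the same law, the upward and downward crossings of each level must balance. To exploit this one has to know that $h$ is itself of the order of $|X'-X|^2$. We derive this by duality from a dimension-free Taylor estimate, Theorem \ref{t:taylor}.

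Three existing tools enter that part of the argument. First order increments are handled by the semigroup method of Ambrosio, Bru\`e and Trevisan \cite{ABT}. Second order increments are measured by touching paraboloids, as in \cite{Caf}, \cite{Cab} and \cite{WZ}, with the Jacobian inequality familiar from \cite{CE}. The Calder\'on--Zygmund decomposition is replaced by an obstacle problem, an idea used by Ouyang, Spector and Stockdale \cite{OSS} to prove the dimension-free weak type $(1,1)$ bound for the Riesz transform.

Section 2 states the results and shows by examples that their hypotheses are needed. Section 3 proves the pointwise estimates, and Section 4 completes the proofs. Two auxiliary lemmas are collected in the Appendix.

\section{Main results and examples}
We write $|\cdot|$ for the Euclidean norm and $r'$ for the conjugate of an exponent $r$. The symbol $\|\cdot\|_r$ is the norm of $L^r(\mu)$ for functions on $\R^d$ and that of $L^r(P)$ for random variables. The distance $W_p(\mu,\nu)$ is the minimum of $\|Y-X\|_p$ over all pairs with $X\sim\mu$ and $Y\sim\nu$. A constant such as $C_p$ depends only on its subscript and may change from line to line.

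\begin{assumption}\label{a:main}
\begin{enumerate}
\item The probability measure $\mu$ on $\R^d$ has a density $e^{-V}$, where $V:\R^d\to(-\infty,\infty]$ is convex.
\item The probability measure $\nu$ on $\R^d$ has a finite moment of order $p$, where $1<p<\infty$.
\end{enumerate}
\end{assumption}

Gaussian measures and uniform measures on convex bodies satisfy the first condition. Recall that every such $\mu$ has moments of all orders.

\begin{definition}\label{d:plan}
We denote by $\pi_0$ the coupling of $\mu$ and $\nu$ whose support is cyclically monotone. For $\eps>0$ we denote by $\pi_\eps$ the coupling of the form
\begin{equation}\label{e:schr}
\pi_\eps(dx,dy)=f_0(x)f_1(y)\,e^{-|y-x|^2/2\eps}\,\mu(dx)\nu(dy),
\end{equation}
where $f_0$ and $f_1$ are positive Borel functions.
\end{definition}

By \cite{McC}, $\pi_0$ exists, is unique, and is the law of $(X,T(X))$, where $X\sim\mu$ and $T$ is the gradient of a convex function. The coupling $\pi_\eps$ exists and is unique by Theorem 1.3 in \cite{GNB}, where the form (\ref{e:schr}) is expressed as cyclical invariance. If $\nu$ has a second moment, then for each $\eps\ge0$ the coupling $\pi_\eps$ minimises $\frac12\int|y-x|^2d\pi$ plus $\eps$ times the entropy of $\pi$ relative to $\mu\otimes\nu$.

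\begin{theorem}\label{t:main}
For every $p\in(1,\infty)$ there is a finite constant $C_p$ with the following property. If $d\ge1$, $\eps\ge0$ and Assumption \ref{a:main} holds, then
\begin{equation}\label{e:main}
\left(\int|y-x|^p\,\pi_\eps(dx,dy)\right)^{1/p}\le C_p\left(W_p(\mu,\nu)+\sqrt{d\eps}\right).
\end{equation}
In particular, the Brenier map satisfies
\[
W_p(\mu,\nu)\le\|T-\id\|_p\le C_p\,W_p(\mu,\nu).
\]
\end{theorem}

\begin{remark}
The term $\sqrt{d\eps}$ cannot be improved. If $\mu=\nu$ is the standard Gaussian measure, $\pi_\eps$ is Gaussian with correlation $\varrho>0$ in each coordinate, where $1-\varrho^2=\eps\varrho$. The coordinates of $y-x$ are then independent with variance $2\eps\varrho/(1+\varrho)$. Hence the left side of (\ref{e:main}) is of order $\sqrt{d\eps}$ for $\eps\le1$, while $W_p=0$. We make no attempt to optimise $C_p$.
\end{remark}

Since the dimension does not appear when $\eps=0$, the estimate passes to sequence spaces. On $\R^{\mathbb N}$ let $|\cdot|$ be the $\ell^2$-norm, possibly infinite, and define $W_p$ accordingly.

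\begin{corollary}\label{c:inf}
Let $\mu$ and $\nu$ be probability measures on $\R^{\mathbb N}$ with $W_2(\mu,\nu)<\infty$. Suppose that, for each $d$, the first $d$ coordinates have a log-concave density under $\mu$. Then there is a coupling $(X,Y)$ attaining $W_2(\mu,\nu)$ such that
\[
\|Y-X\|_p\le C_p\,W_p(\mu,\nu)\qquad\mbox{for all }p\in(1,\infty).
\]
\end{corollary}

When $\mu$ is the product of standard Gaussian measures, this is the Wiener space with the Cameron--Martin cost. If also $\nu\ll\mu$, Feyel and \"Ust\"unel \cite{FU} proved that the optimal coupling is unique and induced by a map. The corollary shows that the displacement of their map is in $L^p$ precisely when $W_p(\mu,\nu)<\infty$.

The first two examples below are applications. The last two concern the hypotheses.

\begin{example}
Let $\eps>0$ and $(X,Y)\sim\pi_\eps$, and let $\beta$ be an independent standard Brownian bridge from $0$ to $0$. The Schr\"odinger bridge is the process
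\[
Z_t=(1-t)X+tY+\sqrt\eps\,\beta_t,\qquad t\in[0,1].
\]
In its own filtration $(\mathcal F_t)$ it satisfies $dZ_t=b_t\,dt+\sqrt\eps\,dB_t$, where $B$ is a Brownian motion and
\[
b_t=E\left[\frac{Z_1-Z_t}{1-t}\,\Big|\,\mathcal F_t\right]=E\left[Y-X-\frac{\sqrt\eps\,\beta_t}{1-t}\,\Big|\,\mathcal F_t\right]
\]
is the drift of the corresponding Doob transform (see \cite{Le}). Theorem \ref{t:main} gives
\[
\|b_t\|_p\le C_p\left(W_p(\mu,\nu)+\sqrt{\frac{d\eps}{1-t}}\right),\qquad t<1.
\]
Suppose that another process, with $d\tilde Z_t=\tilde b_t\,dt+\sqrt\eps\,d\tilde B_t$, has the laws $\mu$ and $\nu$ at times $0$ and $1$. Then $W_p(\mu,\nu)\le\|\tilde Z_1-\tilde Z_0\|_p$, and therefore
\[
\int_0^1\|b_t\|_p\,dt\le C_p\left(\int_0^1\|\tilde b_t\|_p\,dt+\sqrt{d\eps}\right).
\]
\end{example}

\begin{example}
Let $F\in L^p(\mu;\R^d)$ have a polar factorisation $F=\nabla\psi\circ s$, where $\psi$ is convex and $s$ preserves $\mu$. If $\nu$ is the law of $F$, the pair $(s,F)$ has law $\pi_0$. Thus
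\[
\|F-s\|_p\le C_p\|F-\tilde s\|_p
\]
for every map $\tilde s$ that preserves $\mu$. The $L^2$-projection onto measure preserving maps is therefore a near-best approximation in every $L^p$ with $1<p<\infty$.
\end{example}

\begin{example}
The theorem fails for $p=1$ and $p=\infty$. Let $\mu$ be uniform on the unit disc of $\R^2$. Take a function $u$ and a divergence-free field $v$, both smooth with compact support in the disc. For small $t>0$ the map $\id+t\nabla u$ is the gradient of a convex function, and the flow $\chi_t$ of $v$ preserves $\mu$. Hence (\ref{e:intro}) implies $t\|\nabla u\|_p\le C\|\id+t\nabla u-\chi_t\|_p$, and in the limit $\|\nabla u\|_p\le C\|\nabla u-v\|_p$. The choice $u=\partial_1\theta$ and $v=(-\partial_2^2\theta,\partial_1\partial_2\theta)$ yields
\[
\|\partial_1\partial_2\theta\|_p\le C\|\Delta\theta\|_p.
\]
This is the classical Calder\'on--Zygmund inequality, which is false at both endpoints.
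\end{example}

\begin{example}
Some condition on $\mu$ is needed for every $p\ne2$. Put $x_0=0$ and $x_i=e_1+\dots+e_i\in\R^d$, so that $|x_i-x_j|^2=|i-j|$. Let $\mu$ be uniform on $\{x_0,\dots,x_{d-1}\}$ and $\nu$ uniform on $\{x_1,\dots,x_d\}$. Every coupling has quadratic cost at least $1$. This value is attained by the shift $x_i\mapsto x_{i+1}$, and also by the map that sends $x_0$ to $x_d$ and fixes the other points. The $L^p$-norms of the two displacements are $1$ and $d^{1/2-1/p}$. One of these two quadratic optimisers therefore exceeds $W_p$ by a factor of at least $d^{|1/2-1/p|}$.
\end{example}

\section{Pointwise estimates}
The following condition is in force until the last step of the proof of Theorem \ref{t:main}. It is used only qualitatively, and none of the constants $C_r$ depends on $\kappa$.

\begin{assumption}\label{a:smooth}
The function $V$ is finite and smooth, and $\nabla^2V\ge\kappa I$ for some $\kappa>0$.
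\end{assumption}

Let $L=\Delta-\nabla V\cdot\nabla$, regarded as a self-adjoint operator on $L^2(\mu)$, and let $P_t=e^{tL}$. For $1<r<\infty$, let $W^{1,r}$ be the space of functions that belong to $L^r(\mu)$ together with their weak gradient. It contains $C_c^\infty(\R^d)$ as a dense subspace. It also supports a Poincar\'e inequality, whose constant will play no role.

We use four known facts about $(P_t)$.
\begin{itemize}
\item[(S1)] (Theorems 3.2.4 and 4.7.2 in \cite{BGL}.) For smooth bounded Lipschitz $f$, $|\nabla P_tf|\le e^{-\kappa t}P_t|\nabla f|$. For bounded $f$, $\|\nabla P_tf\|_\infty\le(2t)^{-1/2}\|f\|_\infty$.
\item[(S2)] (Wang's Harnack inequality, Theorem 5.6.1 in \cite{BGL}.) For $f\ge0$ and $\alpha>1$,
\[
(P_tf(z))^\alpha\le P_t(f^\alpha)(x)\exp\left(\frac{\alpha|x-z|^2}{4(\alpha-1)t}\right).
\]
\item[(S3)] (The maximal theorem, Chapter III in \cite{St}.) For $1<r<\infty$, $\|\sup_{t>0}P_t|f|\|_r\le C_r\|f\|_r$.
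\item[(S4)] (Bakry \cite{Ba}; see \cite{CD} for explicit constants.) For $1<r<\infty$ the Riesz transform $\mathcal R=\nabla(-L)^{-1/2}$, set to zero on constants, has norm at most $C_r$ on $L^r(\mu)$. Conversely, $\|(-L)^{1/2}f\|_r\le C_r\|\nabla f\|_r$ for $f\in C_c^\infty(\R^d)$.
\end{itemize}

Our class of test functions, $\cD$, consists of all $\varphi$ in the domain of $L$ for which $L\varphi$ is bounded. If $f$ is bounded with mean zero, the solutions of $L\varphi=f$ in $\cD$ are $-\int_0^\infty P_tf\,dt$ plus constants. Since (S1) gives $\|\nabla P_tf\|_\infty\le e^{-\kappa t/2}t^{-1/2}\|f\|_\infty$, every $\varphi\in\cD$ is Lipschitz. Then $\Delta\varphi$ is locally bounded, so $\varphi\in W^{2,r}_{loc}(\R^d)$ for every finite $r$, and in particular $\varphi\in C^1$. By density,
\begin{equation}\label{e:ibp}
\int\nabla w\cdot\nabla\varphi\,d\mu=-\int w\,L\varphi\,d\mu,\qquad w\in W^{1,r},\ \varphi\in\cD.
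\end{equation}

\begin{lemma}\label{l:helm}
Let $1<r<\infty$ and $F\in L^r(\mu;\R^d)$. There is $w\in W^{1,r}$ such that $\|\nabla w\|_r\le C_r\|F\|_r$ and
\[
\int\nabla w\cdot\nabla\varphi\,d\mu=\int F\cdot\nabla\varphi\,d\mu,\qquad\varphi\in\cD.
\]
\end{lemma}
\begin{proof}
The operator $\mathcal R$ maps the mean zero functions of $L^2(\mu)$ isometrically onto $\{\nabla w:w\in W^{1,2}\}$. Thus $\mathcal R\mathcal R^*$ is the orthogonal projection onto that space. For bounded $F$, take the mean zero function $w$ with $\nabla w=\mathcal R\mathcal R^*F$, and apply (S4) with the exponents $r$ and $r'$. The general case follows by approximating $F$, since the Poincar\'e inequality makes the corresponding functions $w$ converge in $W^{1,r}$.
\end{proof}

The next lemma follows the argument of \cite{ABT}. We give the proof in order to keep track of the constant.

\begin{lemma}\label{l:first}
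Let $1<r<\infty$ and $w\in W^{1,r}$. There is a Borel function $g:\R^d\to[0,\infty]$ such that $\|g\|_r\le C_r\|\nabla w\|_r$ and
\[
|w(y)-w(x)|\le|y-x|\,(g(x)+g(y)),\qquad x\ne y.
\]
\end{lemma}
\begin{proof}
As $g$ may be set to $\infty$ on a null set, it suffices to consider $x$ and $y$ outside such a set. Suppose first that $w\in C_c^\infty(\R^d)$. Put $\alpha=(1+r)/2$ and
\[
g_1=\sup_{t>0}P_t|(-L)^{1/2}w|,\qquad g_2=\Big(\sup_{t>0}P_t|\nabla w|^\alpha\Big)^{1/\alpha}.
\]
By (S3) and (S4), both functions have $L^r$-norm at most $C_r\|\nabla w\|_r$. The spectral theorem gives
\[
P_tw-w=\frac1{\sqrt\pi}\int_0^\infty\left(\frac{\chf_{[s>t]}}{\sqrt{s-t}}-\frac1{\sqrt s}\right)P_s(-L)^{1/2}w\,ds.
\]
Hence $|P_tw-w|\le4\sqrt{t/\pi}\,g_1$ for all rational $t>0$, outside one null set. Given $x\neq y$, choose a rational $t$ between $|y-x|^2$ and $2|y-x|^2$. At each point $z$ of the segment $[x,y]$, (S1) and (S2) yield $|\nabla P_tw(z)|\le e^{1/(4\alpha-4)}g_2(x)$. Comparing $w$ with $P_tw$ at both ends, we see that $g=C_r(g_1+g_2)$ has the required property.

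A non-constant $w\in W^{1,r}$ can be written as an a.e.\ convergent series $\sum_kw_k$, with $w_k\in C_c^\infty(\R^d)$ and $\sum_k\|\nabla w_k\|_r\le2\|\nabla w\|_r$. It remains to add the functions $g$ associated with the $w_k$.
\end{proof}

We also need the analogue for the remainder
\[
R_\varphi(x,y)=\varphi(y)-\varphi(x)-\nabla\varphi(x)\cdot(y-x).
\]
It cannot be obtained by integrating $\nabla^2\varphi$ along $[x,y]$. Even if both endpoints have law $\mu$, the intermediate points may have singular laws.

\begin{theorem}\label{t:taylor}
Let $1<r<2$ and $\varphi\in\cD$. There is a Borel function $G:\R^d\to[0,\infty]$ such that $\|G\|_r\le C_r\|L\varphi\|_r$ and
\[
|R_\varphi(x,y)|\le|y-x|^2\,(G(x)+G(y)),\qquad x\ne y.
\]
\end{theorem}
\begin{proof}
Put $f=L\varphi$ and $\omega(t)=\min(t^2,|t|)$. Fix $\Lambda>0$ and let $I=\int\omega(f/\Lambda)\,d\mu$. We first construct a Borel set $N$ with $\mu(N)\le23I$ such that
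\begin{equation}\label{e:onesided}
R_\varphi(x,y)\ge-\frac\Lambda2|y-x|^2,\qquad x,y\notin N.
\end{equation}

{\bf Step 1: Removing the large values of $f$.} Let $U$ be the function of Lemma \ref{l:obstacle}, and put $O=\{U>0\}$, $\tilde\varphi=\varphi+U\in\cD$ and $\tilde f=L\tilde\varphi$. Almost everywhere, $\tilde f\le\Lambda$, $\tilde f=\Lambda$ on $O$, and $\tilde f=f$ off $O$. Since $f$ and $\tilde f$ both have mean zero,
\[
\Lambda\mu(O)=\int_Of\,d\mu\le\frac\Lambda2\mu(O)+\int_{[f>\Lambda/2]}f\,d\mu.
\]
As $t\le2\omega(t)$ for $t>1/2$, we obtain
\begin{equation}\label{e:O}
\mu(O)\le4I,\qquad\int\omega(\tilde f/\Lambda)\,d\mu\le I+\mu(O)\le5I.
\end{equation}

{\bf Step 2: The contact set.} Consider the closed set
\[
K=\Big\{x:\ R_{\tilde\varphi}(x,y)\ge-\frac\Lambda2|y-x|^2\mbox{ for all }y\in\R^d\Big\}
\]
and the map $\Theta(x)=x+\nabla\tilde\varphi(x)/\Lambda$. For every $z$, the function $\tilde\varphi+\frac\Lambda2|\cdot-z|^2$ attains its minimum, because $\tilde\varphi$ is Lipschitz. A minimiser $x$ satisfies $\Theta(x)=z$ and belongs to $K$. Thus $\Theta(K)=\R^d$.

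The continuous map $\Theta$ belongs to $W^{1,s}_{loc}$ for some $s>d$. It is therefore differentiable a.e.\ and obeys the area formula \cite{MM}. At a.e.\ point of $K$ the symmetric matrix $\nabla\Theta$ is non-negative, by the definition of $K$. Applying $1+t\le e^t$ to its eigenvalues gives
\[
0\le\det\nabla\Theta\le e^{\Delta\tilde\varphi/\Lambda}\qquad\mbox{a.e.\ on }K.
\]
By convexity, $V\circ\Theta\ge V+\nabla V\cdot\nabla\tilde\varphi/\Lambda$. Consequently,
\[
1=\int_{\Theta(K)}e^{-V}dz\le\int_Ke^{-V\circ\Theta}\det\nabla\Theta\,dx\le\int_Ke^{\tilde f/\Lambda}d\mu.
\]
Now $e^t-1-t\le\omega(t)$ for $t\le1$, and $\tilde f$ has mean zero. So (\ref{e:O}) implies
\[
\int_{K^c}e^{\tilde f/\Lambda}d\mu\le\int\left(e^{\tilde f/\Lambda}-1-\tilde f/\Lambda\right)d\mu\le5I.
\]
It follows that $\mu(K^c)\le5eI+\mu(\tilde f<-\Lambda)\le(5e+5)I$.

Let $N=K^c\cup O$, so that $\mu(N)\le23I$. Off $O$ the non-negative $C^1$ function $U$ vanishes together with its gradient. Hence $R_\varphi(x,y)=R_{\tilde\varphi}(x,y)$ for $x,y\notin O$, which proves (\ref{e:onesided}).

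{\bf Step 3: Summing over $\Lambda$.} Apply (\ref{e:onesided}) to $\varphi$ and $-\varphi$ with $\Lambda=2^j$, $j\in\mathbb Z$. We obtain sets $N_j$ with $\mu(N_j)\le46\int\omega(2^{-j}f)\,d\mu$, such that $|R_\varphi(x,y)|\le2^{j-1}|y-x|^2$ for $x,y\notin N_j$. Define $G(x)=\sup\{2^j:x\in N_j\}$, with $\sup\emptyset=0$.

If $G(x)\vee G(y)=2^j$, both points lie outside $N_{j+1}$, and the required inequality holds. If $G(x)\vee G(y)=0$, they lie outside every $N_j$, so $R_\varphi(x,y)=0$. Finally, since $1<r<2$,
\[
\|G\|_r^r\le46\int\sum_{j\in\mathbb Z}2^{jr}\omega(2^{-j}f)\,d\mu\le C_r\|f\|_r^r.\qedhere
\]
\end{proof}

\section{Couplings of a measure with itself}
Let $X$ and $X'$ be random variables on one probability space, each with law $\mu$, and put $J=X'-X$. Note that $J$ has moments of all orders. We call $h\in W^{1,p}$ a {\em potential} of the pair $(X,X')$ if
\begin{equation}\label{e:pot}
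\int\nabla h\cdot\nabla\varphi\,d\mu=E[\nabla\varphi(X)\cdot J],\qquad\varphi\in\cD.
\end{equation}
Because the two laws agree, the right side vanishes to first order in $J$. The next lemma makes this quantitative: short steps contribute to $h$ only through their squares.

\begin{lemma}\label{l:split}
Let $h$ be a potential of $(X,X')$, and let $1<a<\infty$, $2<q<\infty$ and $\tau>0$. Then $h=k+\ell$, where $k\in L^q(\mu)$ and $\ell\in W^{1,a}$ satisfy
\[
\|k\|_q^q\le C_q\,E\big[|J|^{2q}\chf_{[|J|\le\tau]}\big],\qquad\|\nabla\ell\|_a^a\le C_a\,E\big[|J|^a\chf_{[|J|>\tau]}\big].
\]
\end{lemma}
\begin{proof}
For $\varphi\in\cD$ write $R_\varphi=R_\varphi(X,X')$. Since $E\varphi(X')=E\varphi(X)$, (\ref{e:ibp}) and (\ref{e:pot}) give
\begin{equation}\label{e:dual}
\int h\,L\varphi\,d\mu=-E[\nabla\varphi(X)\cdot J]=E[R_\varphi].
\end{equation}
Theorem \ref{t:taylor} with $r=q'$ and H\"older's inequality yield
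\[
\big|E\big[R_\varphi\chf_{[|J|\le\tau]}\big]\big|\le C_q\big\||J|^2\chf_{[|J|\le\tau]}\big\|_q\,\|L\varphi\|_{q'}.
\]
By the Hahn--Banach theorem there is a function $k$, with the stated bound, such that $E[R_\varphi\chf_{[|J|\le\tau]}]=\int k\,L\varphi\,d\mu$ for all $\varphi\in\cD$.

For the long steps we use Lemma \ref{l:first} with $r=a'$. It gives $|R_\varphi|\le|J|(g(X)+g(X')+|\nabla\varphi(X)|)$, whence
\[
\big|E\big[R_\varphi\chf_{[|J|>\tau]}\big]\big|\le C_a\big\|J\chf_{[|J|>\tau]}\big\|_a\,\|\nabla\varphi\|_{a'}.
\]
The Hahn--Banach theorem represents this functional as $-\int F\cdot\nabla\varphi\,d\mu$, with $\|F\|_a\le C_a\|J\chf_{[|J|>\tau]}\|_a$. By Lemma \ref{l:helm} and (\ref{e:ibp}), it equals $\int\ell\,L\varphi\,d\mu$ for some $\ell\in W^{1,a}$ with the stated bound.

In view of (\ref{e:dual}), $h-k-\ell$ integrates to zero against every bounded function of mean zero. It is therefore a constant, which we add to $\ell$.
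\end{proof}

\begin{proposition}\label{p:core}
Let $1<p<\infty$ and let $h$ be a potential of $(X,X')$. Suppose that a random variable $\sigma\ge0$ satisfies
\begin{equation}\label{e:lyap}
h(X')-h(X)\ge\frac14|J|^2-\sigma^2\quad\mbox{a.s.}
\end{equation}
Then $\|J\|_p\le C_p\|\sigma\|_p$.
\end{proposition}
\begin{proof}
Put $a=\min\{2,(1+p)/2\}$ and $q=p+2$, so that $1<a<p<2q$. Let $A,M\ge1$ be constants to be chosen, and fix $\lambda>0$. Write $h=k+\ell$ as in Lemma \ref{l:split} with $\tau=M\lambda$. Let $g$ be associated with $\ell$ by Lemma \ref{l:first}, with $r=a$.

The function $\ell$ is $2\lambda$-Lipschitz on the set $\{g\le\lambda\}$. Let $\bar\ell$ be a $2\lambda$-Lipschitz function on $\R^d$ that agrees with $\ell$ on this set, and put
\[
H=h-\bar\ell,\qquad\gamma=2\min\{g(X)+g(X'),\lambda\}.
\]
Then $|\bar\ell(X')-\bar\ell(X)|\le\gamma|J|$. Indeed, either $\gamma=2\lambda$, or both points lie in $\{g\le\lambda\}$, where $\bar\ell=\ell$. Since $\gamma|J|\le\frac18|J|^2+2\gamma^2$, (\ref{e:lyap}) implies
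\begin{equation}\label{e:lyapH}
H(X')-H(X)\ge\frac18|J|^2-\sigma^2-2\gamma^2.
\end{equation}
As $a\le2$, and $H=k$ a.e.\ on $\{g\le\lambda\}$, we also have, for every $c>0$,
\begin{equation}\label{e:tails}
E\gamma^2\le16\lambda^{2-a}\|g\|_a^a,\qquad\mu(|H|>c\lambda^2)\le\frac{\|g\|_a^a}{\lambda^a}+\frac{\|k\|_q^q}{c^q\lambda^{2q}}.
\end{equation}

We now balance the crossings of the levels of $H$ between $\lambda^2$ and $A\lambda^2$ in absolute value. Define
\[
\Phi(t)=\int_0^t\chf_{[\lambda^2\le|s|\le A\lambda^2]}\,ds,\qquad D=\Phi(H(X'))-\Phi(H(X)).
\]
The function $\Phi$ is bounded, and $X$ and $X'$ have the same law. Hence $ED^+=ED^-$.

Consider the event on which
\[
|J|>10\lambda,\qquad\sigma\le\lambda,\qquad|H(X)|\vee|H(X')|\le A\lambda^2.
\]
On it, (\ref{e:lyapH}) and $\gamma\le2\lambda$ give $H(X')-H(X)\ge3\lambda^2$. Inside $[-A\lambda^2,A\lambda^2]$ the slope of $\Phi$ is $1$ except on an interval of length $2\lambda^2$. So $D\ge\lambda^2$ on this event, and
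\begin{equation}\label{e:up}
P(|J|>10\lambda)\le P(\sigma>\lambda)+2\mu(|H|>A\lambda^2)+\lambda^{-2}ED^-.
\end{equation}

Next we bound $D^-$. As $\Phi$ is non-decreasing and $1$-Lipschitz, (\ref{e:lyapH}) gives $D^-\le\sigma^2+2\gamma^2$. Moreover, $|D|\le2A\lambda^2$, and $D=0$ if $|H(X)|\vee|H(X')|\le\lambda^2$. Distinguishing whether or not $\sigma>\lambda/A$, we find
\begin{equation}\label{e:down}
D^-\le2\gamma^2+2A\lambda^2\chf_{[\sigma>\lambda/A]}+\frac{\lambda^2}{A^2}\chf_{[|H(X)|\vee|H(X')|>\lambda^2]}.
\end{equation}
Insert (\ref{e:down}) into (\ref{e:up}), and use (\ref{e:tails}) with $c=A$ and $c=1$. Since $A^{-q}\le A^{-2}$, Lemmas \ref{l:first} and \ref{l:split} lead to
\begin{align*}
P(|J|>10\lambda)\le{}&3A\,P(\sigma>\lambda/A)+\frac{C_p}{\lambda^a}E\big[|J|^a\chf_{[|J|>M\lambda]}\big]\\
&+\frac{C_p}{A^2\lambda^{2q}}E\big[|J|^{2q}\chf_{[|J|\le M\lambda]}\big].
\end{align*}
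This holds for every $\lambda>0$, and $C_p$ does not depend on $A$ or $M$. Multiplying by $p\lambda^{p-1}$ and integrating over $(0,\infty)$, we obtain, because $a<p<2q$,
\[
10^{-p}E|J|^p\le3A^{p+1}E\sigma^p+C_p\left(M^{a-p}+A^{-2}M^{2q-p}\right)E|J|^p.
\]
Choose first $M$ and then $A$, depending only on $p$, so that the coefficient of $E|J|^p$ on the right is at most $10^{-p}/2$. As $E|J|^p$ is finite, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose for now that Assumption \ref{a:smooth} holds and that $\nu$ has finite support. By gluing, construct random variables $X,X',Y$ such that $(X,Y)\sim\pi_\eps$ and $(X',Y)$ is a coupling of $\mu$ and $\nu$ attaining $W_p$. Put $J=X'-X$ and $S=Y-X'$. Then
\[
Y-X=J+S,\qquad\|S\|_p=W_p(\mu,\nu).
\]
We claim that there are a convex Lipschitz function $\psi$ and a random variable $\xi\ge0$ such that
\begin{equation}\label{e:claim}
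\nabla\psi(X)=E[Y|X],\quad\psi(X')-\psi(X)\ge Y\cdot J-\xi,\quad\|\sqrt\xi\|_p\le C_p\sqrt{d\eps}.
\end{equation}

{\bf Case 1: $\eps=0$.} Here $Y=\nabla\psi(X)$ for a convex function $\psi$. It is finite and Lipschitz because $\mu$ has a positive density and $Y$ is bounded. Thus (\ref{e:claim}) holds with $\xi=0$.

{\bf Case 2: $\eps>0$.} Let $y_1,\dots,y_m$ be the atoms of $\nu$. By (\ref{e:schr}) there are constants $c_i>0$ such that
\[
P(Y=y_i|X=x)=c_i\,e^{(x\cdot y_i-\psi(x))/\eps},\qquad\psi(x)=\eps\log\sum_{i=1}^mc_i\,e^{x\cdot y_i/\eps}.
\]
This $\psi$ is convex and Lipschitz, and $\nabla\psi(X)=E[Y|X]$. Given $Y=y$, the density of $X$ is proportional to $e^{-V_y}$, where
\[
V_y(x)=V(x)+\frac{\psi(x)-x\cdot y}\eps
\]
is convex. We have
\[
\psi(X')-\psi(X)-Y\cdot J=\eps\big(V_Y(X')-V_Y(X)\big)-\eps\big(V(X')-V(X)\big)\ge-\xi,
\]
where
\[
\xi=\eps\big(V_Y(X)-\inf V_Y\big)+\eps\big(V(X')-\inf V\big).
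\]
Lemma \ref{l:info}, applied to $X$ conditionally on $Y$ and to $X'$, gives $\|\sqrt\xi\|_p\le C_p\sqrt{d\eps}$. The claim is proved.

In both cases let $u(x)=\psi(x)-\frac12|x|^2$. Then $u\in W^{1,p}$, and (\ref{e:claim}) becomes
\begin{equation}\label{e:u}
\nabla u(X)=E[J+S|X],\qquad u(X')-u(X)\ge\frac12|J|^2+S\cdot J-\xi.
\end{equation}
Apply Lemma \ref{l:helm}, with $r=p$, to the field $F$ defined by $F(X)=E[S|X]$. We obtain $w\in W^{1,p}$ such that $\|\nabla w\|_p\le C_p\|S\|_p$ and
\[
\int\nabla w\cdot\nabla\varphi\,d\mu=E[\nabla\varphi(X)\cdot S],\qquad\varphi\in\cD.
\]
By the first part of (\ref{e:u}), $h=u-w$ is a potential of $(X,X')$. Let $g$ be associated with $w$ by Lemma \ref{l:first}, and put $\rho=|S|+g(X)+g(X')$, so that $\|\rho\|_p\le C_p\|S\|_p$. By the second part of (\ref{e:u}),
\[
h(X')-h(X)\ge\frac12|J|^2-\rho|J|-\xi\ge\frac14|J|^2-(\rho+\sqrt\xi)^2.
\]
Proposition \ref{p:core} now yields $\|J\|_p\le C_p(\|S\|_p+\sqrt{d\eps})$. Since $Y-X=J+S$, this proves (\ref{e:main}).

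It remains to remove the additional hypotheses. Let $\mu$ and $\nu$ satisfy only Assumption \ref{a:main}. Define $\mu_n$ by convolving $\mu$ with the centred Gaussian measure of covariance $I/n$, multiplying the density by $e^{-|x|^2/2n}$, and normalising. Convolution preserves log-concavity, so $\mu_n$ satisfies Assumption \ref{a:smooth} with $\kappa=1/n$. The measures $\mu_n$ converge weakly to $\mu$ and their moments of each order are bounded, whence $W_p(\mu_n,\mu)\to0$. Choose finitely supported $\nu_n$ with $W_p(\nu_n,\nu)\to0$.

Let $\pi^n_\eps$ be the coupling of $\mu_n$ and $\nu_n$ given by Definition \ref{d:plan}. Then $\pi^n_\eps\to\pi_\eps$ weakly. For $\eps>0$ this is Theorem 1.4 in \cite{GNB}, which asserts that these couplings converge weakly whenever their marginals do. For $\eps=0$, every limit point has cyclically monotone support and therefore equals $\pi_0$, by \cite{McC}. The left side of (\ref{e:main}) is weakly lower semicontinuous in the coupling, and $W_p(\mu_n,\nu_n)\to W_p(\mu,\nu)$. Hence the inequality passes to the limit.
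\end{proof}

\begin{proof}[Proof of Corollary \ref{c:inf}]
Let $\mu_d$ and $\nu_d$ be the laws of the first $d$ coordinates. Then $W_r(\mu_d,\nu_d)\le W_r(\mu,\nu)$ for all $r$. In particular, $\nu_d$ has a finite moment of order $r$ whenever $W_r(\mu,\nu)<\infty$.

Extend the Brenier coupling of $\mu_d$ and $\nu_d$ to a coupling $\pi^d$ of $\mu$ and $\nu$, by sampling the remaining coordinates from their conditional laws. The couplings of $\mu$ and $\nu$ form a weakly compact set, so a subsequence of $(\pi^d)$ converges to a coupling $\pi$. For $m\le d$, Theorem \ref{t:main} gives
\[
\int\Big(\sum_{i\le m}(y_i-x_i)^2\Big)^{p/2}d\pi^d\le\big(C_pW_p(\mu,\nu)\big)^p,
\]
and for $p=2$ this holds with constant $1$. The integrand is continuous and non-negative, so the same bounds hold for $\pi$. Letting $m\to\infty$ completes the proof.
\end{proof}

\appendix
\section{Some technical results}
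The first lemma is the classical Lewy--Stampacchia estimate for the obstacle problem, adapted to $L$.

\begin{lemma}\label{l:obstacle}
Suppose that Assumption \ref{a:smooth} holds. Let $f$ be bounded with mean zero and let $\Lambda>0$. There is a non-negative $U\in\cD$ such that, almost everywhere,
\[
f+LU\le\Lambda,\qquad f+LU=\Lambda\mbox{ on }\{U>0\},\qquad LU=0\mbox{ on }\{U=0\}.
\]
\end{lemma}
\begin{proof}
Consider the functional
\[
\frac12\int|\nabla U|^2d\mu+\int(\Lambda-f)U\,d\mu
\]
on the non-negative elements of $W^{1,2}$. Since $f$ has mean zero, the Poincar\'e inequality bounds it from below by $\frac12\|\nabla U\|_2^2-\kappa^{-1/2}\|f\|_2\|\nabla U\|_2+\Lambda\|U\|_1$. It is thus convex, continuous and coercive, and has a minimiser $U$. Put $O=\{U>0\}$ and
\[
m(\zeta)=\int\nabla U\cdot\nabla\zeta\,d\mu+\int(\Lambda-f)\zeta\,d\mu,\qquad\zeta\in W^{1,2}.
\]
By minimality, $m(\tilde U-U)\ge0$ for every non-negative $\tilde U\in W^{1,2}$.

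Let $0\le\zeta\in C_c^\infty(\R^d)$. The choice $\tilde U=U+\zeta$ gives $m(\zeta)\ge0$. The choice $\tilde U=(U-\delta\zeta)^+$, with $\delta>0$, gives $m(U\wedge\delta\zeta)\le0$. Discarding the term $\int_{[U\le\delta\zeta]}|\nabla U|^2d\mu$ and dividing by $\delta$, we get
\[
\int_{[U>\delta\zeta]}\nabla U\cdot\nabla\zeta\,d\mu+\int(\Lambda-f)\Big(\frac U\delta\wedge\zeta\Big)d\mu\le0.
\]
Let $\delta\to0$ and recall that $\nabla U=0$ a.e.\ off $O$. The result is
\[
0\le m(\zeta)\le\int_{O^c}(\Lambda-f)\zeta\,d\mu.
\]
Hence $m(\zeta)=\int\eta\zeta\,d\mu$ for a bounded function $\eta\ge0$ that vanishes on $O$. This means that $U\in\cD$ and $f+LU=\Lambda-\eta$, which proves the first two assertions. Since $U\in W^{2,2}_{loc}$, its first and second derivatives vanish a.e.\ on $\{U=0\}$, which proves the third.
\end{proof}

The second lemma is an elementary form of the concentration of information for log-concave laws. Sharper statements can be found in \cite{BM}.

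\begin{lemma}\label{l:info}
Let $Z$ have a density proportional to $e^{-Q}$, where $Q:\R^d\to\R$ is convex. Then $\|(Q(Z)-\inf Q)^{1/2}\|_p\le C_p\sqrt d$ for every $p\ge1$.
\end{lemma}
\begin{proof}
For each $x_0\in\R^d$, convexity gives
\[
\int e^{-(Q(x)+Q(x_0))/2}dx\le\int e^{-Q((x+x_0)/2)}dx=2^d\int e^{-Q(x)}dx.
\]
Letting $Q(x_0)$ decrease to $\inf Q$, we obtain $E\exp\big(\frac12(Q(Z)-\inf Q)\big)\le2^d$. Therefore
\[
P\big(Q(Z)-\inf Q>2d\log2+t\big)\le e^{-t/2},\qquad t>0,
\]
and the assertion follows by integration.
\end{proof}
\end{document}
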